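\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{problem}{Problem}
\newcommand{\CC}{{\bf C}}
\newcommand{\EE}{{\bf E}}
\newcommand{\FF}{{\bf F}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\csa}{$C^*$-algebra}

\begin{document}

\title[Banach space quotients of $B(H)$]{Banach space quotients of
$B(H)$ and the representation of noncommutative $L_p$-spaces by
matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A \csa\ is shown to have Kirchberg's property QWEP as soon as its
bidual is isomorphic, as a Banach space, to a quotient of $B(H)$.
Hence QWEP is an isomorphic invariant, and there are Hilbertian
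operator spaces, complemented in the predual of a factor, which have
no matrix model up to any constant. For $p\ne2$, the size of the
matrices needed to reproduce the $k$-dimensional subspaces of the
Schatten class $S_p$ within a fixed distortion is shown to outgrow
every computable function of $k$.
\end{abstract}

\maketitle

\section*{Introduction and Preliminaries}

A theorem of Kirchberg (\cite{Kir93}; see also \cite{Oza04} and
\cite{Pis20}) asserts that the predual of a von Neumann algebra $M$
is finitely representable in the trace class $S_1$ if and only if $M$
is QWEP, that is, a quotient of a \csa\ with the weak expectation
property. This happens exactly when $M$ is isometric to a quotient of
some $B(H)$. For a II$_1$ factor with separable predual, QWEP is
equivalent to embeddability in an ultrapower of the hyperfinite
factor. By the work of Ji, Natarajan, Vidick, Wright and Yuen
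\cite{JNVWY}, there are factors without this property.

Like the solution of the contractive projection problem
\cite{FriRus85}, Kirchberg's theorem extracts a Jordan structure from
an exact equality of norms. Neal and Russo \cite{NeaRus06} carried
this rigidity a long way in the Hilbertian case. They proved that if
the range of a contractive projection on any \csa\ is an
$n$-dimensional Hilbert space, then, apart from a summand annihilated
by the projection, it is a space of creation operators on a subspace
of the anti-symmetric Fock space (see \cite{NeaRicRus06} for infinite
dimensions). So a model by matrices exists, whatever the ambient
algebra may be, and its size is at most $2^n$. We ask what can be
said about the existence and the size of matrix models once a
multiplicative constant is allowed and the Jordan structure is no
longer available.

We first settle the question of existence for von Neumann algebras.
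Theorem~\ref{thm:1} says that Kirchberg's theorem is true with an
arbitrary constant: if $M$ is merely isomorphic to a quotient of
$B(H)$, then $M$ is QWEP. It follows that QWEP passes to quotients in
the category of Banach spaces. The closest earlier results known to
us are the isometric theorem, its operator space version
\cite{EffJunRua00}, and Haagerup's theorem that a von Neumann
subalgebra which is the range of a completely bounded projection is
also the range of a conditional expectation (see \cite{Pis20}). To
our knowledge it was not known that any von Neumann algebra fails to
be isomorphic to a quotient of $B(H)$.

The obstruction is already visible on Hilbert spaces. The familiar
Hilbertian subspaces of preduals, such as those of \cite{AraFri78}
and the subquotients of $R\oplus C$ (\cite{Jun05}, \cite{HaaMus07}),
can be realized by means of creation operators in the predual of a
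hyperfinite algebra. In Theorem~\ref{thm:2} we attach to a II$_1$
factor $M$ a complemented Hilbertian subspace of a predual, for which
such a realization can exist only if $M$ is QWEP.

We then turn to size. A $k$-dimensional subspace of a commutative
$L_p$-space embeds almost isometrically in $\ell_p^m$ with $m$
polynomial in $k$ (\cite{BouLinMil89}, \cite{Tal90}). Naor, Pisier
and Schechtman \cite{NaoPisSch20} asked whether, with bounded
distortion, the same is true of $S_1$ and the spaces $S_1^m$ of
$m\times m$ matrices. Regev and Vidick \cite{RegVid20} used the
anticommutation relations to show that $m$ must be exponential when
the distortion tends to $1$ at a polynomial rate. We show in
Theorem~\ref{thm:4} that for every $p\ne2$ and every fixed distortion,
and even for distortions close to a power of $k$, no computable
function of $k$ will do. The same method gives a factor whose
$L_p$-spaces are polynomially far from $S_p$ (Theorem~\ref{thm:3}).
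These two theorems use \cite{JNVWY}; the proofs of
Theorems~\ref{thm:1} and~\ref{thm:2} do not.

Several ideas are borrowed. The fourth moment computation in
section~\ref{sec:1} is a case of the iterated Khintchine inequality
of \cite{HaaPis93}. The passage from a fourth moment to a
representation is analogous to the inverse theorem of Gowers and
Hatami \cite{GowHat17}, and it ends with the averaging argument of
Popa \cite{Pop06}. Encoding operator relations by trace norms is the
idea of \cite{RegVid20}, and our use of tensor powers descends from
the non-distortion argument of James \cite{Jam64}.

Recall that the {\it distortion} of a linear embedding $u$ is
$\|u\|\|u^{-1}\|$. A Banach space $X$ is {\it crudely finitely
representable} in $Y$ if its finite-dimensional subspaces embed in
$Y$ with uniformly bounded distortion. For operator spaces we follow
\cite{Pis03}. A {\it tracial algebra} is a von Neumann algebra with a
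faithful normal tracial state, always written $\tau$, and its corners
carry the normalized trace. The symbol $\Tr$ denotes the usual trace
on $B(H)$, and $\EE$ denotes expectation.

We use the following permanence properties (\cite{Kir93},
\cite[Section 4]{Oza04}). Type I algebras are QWEP. The property
passes to quotients, $\ell_\infty$-sums, opposite algebras, corners
and ranges of conditional expectations, and from $M$ to $M\vt B(H)$.
In particular it passes to tracial ultraproducts and to von Neumann
subalgebras of tracial algebras. A \csa\ is QWEP if and only if its
bidual is.

We also use limits in measure. If $N$ is the tracial ultraproduct of
$(N_i)$, a family $x_i\in L_1(N_i)$ with bounded norms determines, by
truncation, an element $x\in L_1(N)$ with $\|x\|_1\le\lim\|x_i\|_1$.
This operation is linear and preserves positivity of matrices. For
$x_i\ge0$ and $\varphi$ bounded and continuous, $\varphi(x)$ is the
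class of $(\varphi(x_i))$. If $(x_i)$ is bounded in $L_2$, then
$\|x\|_2\le\lim\|x_i\|_2$ and $\|x\|_1=\lim\|x_i\|_1$.

The plan of the paper is this. Section~\ref{sec:1} contains the
isomorphic characterization of QWEP, and section~\ref{sec:2} its
application to Hilbertian operator spaces. In section~\ref{sec:3} we
prove a stability estimate for Clarkson's inequality and amplify it
by tensor powers. In section~\ref{sec:4} we deduce the lower bounds
for matrix models and list some open problems.

\section{Banach space quotients of $B(H)$}\label{sec:1}

We begin by replacing a surjection from $B(H)$ by a map into a
tracial algebra. It is essential that the constant $K$ below does not
depend on $\varepsilon$.

\begin{lemma}\label{lem:model}
Let $M$ be a tracial algebra of type {\rm II}$_1$ which is isomorphic
to a quotient of $B(H)$. There is $K\ge1$ such that for every
$\varepsilon>0$ there are a nonzero corner $M_0$ of $M$, a QWEP
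tracial algebra $N$, and a linear map $S:M_0\to L_2(N)$ with these
properties.
\begin{description}
\item[(i)] $\|Sx\|_q\le K\|x\|_q$ for $q=4/3$ and $q=2$.
\item[(ii)] For each unitary $u\in M_0$ we have $\|Su\|_1\ge1/K$, and
there is $y(u)\in N$ with $\|y(u)\|\le K$ and
$\|Su-y(u)\|_1\le\varepsilon$.
\end{description}
\end{lemma}

\begin{proof}
Let $Q:B(H)\to M$ be a surjection of norm one. Its adjoint restricts
to $T:L_1(M)\to B(H)^*$, and for some $D\ge1$,
\[
D^{-1}\|x\|_1\le\|Tx\|\le\|x\|_1 .
\]
Fix a small $\eta>0$. The constants implied by $O(\cdot)$ will be
absolute.

By the Russo--Dye theorem there is a unitary $y_0$ with
$\|Qy_0\|>1-\eta$. Write $Qy_0=v|Qy_0|$ with $v$ unitary, let $e\ne0$
be the spectral projection of $|Qy_0|$ for $(1-\eta,1]$, and put
$M_0=eMe$. Replace $Q$ by $y\mapsto ev^*Q(y_0y)e$. The new map $T$,
defined on $L_1(M_0)$, satisfies the same two inequalities, and also
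$\langle Tx,1\rangle\ge(1-\eta)\tau(x)$ for $x\ge0$.

Let $E$ be a finite-dimensional subspace of $M_0$ containing $1$. The
principle of local reflexivity gives $T_E:E\to S_1(H)$ with
\[
(2D)^{-1}\|x\|_1\le\|T_Ex\|_1\le(1+\eta)\|x\|_1,\qquad
\Tr T_Ex=\langle Tx,1\rangle .
\]
For $z\in S_1$, the Cauchy--Schwarz inequality gives
$\|z-|z|\|_1^2\le2\|z\|_1(\|z\|_1-\re\Tr z)$. So if $x\in E$ and
$0\le x\le1$, each of $T_Ex$, $T_E(1-x)$, $T_E1$ is within
$O(\eta^{1/2})$ of its modulus. Put $d_0=|T_E1|$ and
$h=|T_Ex|+|T_E(1-x)|$. Then $\|h-d_0\|_1=O(\eta^{1/2})$, and
$|T_Ex|=h^{1/2}ch^{1/2}$ with $0\le c\le1$. The Powers--St{\o}rmer
inequality $\|h^{1/2}-d_0^{1/2}\|_2^2\le\|h-d_0\|_1$ now yields
\[
\|T_Ex-d_0^{1/2}cd_0^{1/2}\|_1=O(\eta^{1/4}).
\]

Give $E$ the norm of $L_2$ and apply the little Grothendieck
inequality \cite{Haa85} to the weak$^*$-continuous map $T_E^*$. There
are positive $d_1,d_2$ of trace one such that
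\[
|\Tr(yT_Ex)|^2\le4\|x\|_2^2\,(\Tr d_1y^*y+\Tr d_2yy^*).
\]
Put $d=d_0+d_1+d_2$, so that $\Tr d\le4$. By Hilbert space duality,
every $x\in E$ satisfies
\begin{equation}\label{eq:gt}
T_Ex=d^{1/2}a+bd^{1/2},\qquad\|a\|_2,\|b\|_2\le2\|x\|_2 .
\end{equation}
If $u$ is unitary and $E$ contains the positive and negative parts of
its real and imaginary parts, then, since $d_0\le d$,
\begin{equation}\label{eq:dom}
\|T_Eu-z\|_1=O(\eta^{1/4})\quad\mbox{for some }z=d^{1/2}cd^{1/2},\
\|c\|\le4 .
\end{equation}

Fix an integer $J\ge512D$. For $0\le\theta<J$ and $l\in{\bf Z}$, put
$w_{\theta l}=\exp(lJ+\theta)$, and let $q_{\theta l}$ be the
spectral projection of $d$ for
$[w_{\theta l},\exp(J)w_{\theta l})$. Let $N_E$ be the direct sum of
the matrix algebras $B(q_{\theta l}H)$, with the traces
$(4J)^{-1}w_{\theta l}\Tr$. The total mass is at most $1$, and we add
a summand $\CC$ if necessary to obtain a state. Define
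\[
\pi(z)=\bigoplus_{\theta,l}w_{\theta l}^{-1}q_{\theta l}zq_{\theta l},
\qquad
\Pi(z)=\frac1J\sum_{\theta,l}q_{\theta l}zq_{\theta l},
\qquad S_E=\pi T_E .
\]
Then $\|\Pi z\|_1\le4\|\pi z\|_1\le\|z\|_1$. Hence
$\|S_Ex\|_1\le\|x\|_1$, and (\ref{eq:gt}) gives
$\|S_Ex\|_2\le2\exp(J/2)\|x\|_2$. For $z$ as in (\ref{eq:dom}),
$\|\pi z\|\le4\exp(J)$ and $\|S_Eu-\pi z\|_1=O(\eta^{1/4})$.

We need a lower bound for $\|S_Eu\|_1$. Let $\lambda_i$ be the
positive eigenvalues of $d$, and use a basis of eigenvectors. The
$(i,j)$-entry of $z-\Pi z$ is
$c_{ij}(\lambda_i\lambda_j)^{1/2}\varphi_{ij}$, where $\varphi_{ij}$
is the proportion of the values of $\theta$ which separate
$\lambda_i$ from $\lambda_j$. Thus $\varphi_{ij}\le(t+1)/J$ with
$t=|\log(\lambda_i/\lambda_j)|$. Since $(t+1)\exp(-t/2)\le2$, the
entries with $\lambda_i\ge\lambda_j$ form a matrix $d^{1/2}a'$ with
$|a'_{ij}|\le2|c_{ij}|\lambda_i^{1/2}/J$. This matrix has trace norm
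at most $2\|c\|(\Tr d)/J$. The remaining entries are treated
symmetrically, so $\|z-\Pi z\|_1\le64/J\le1/(8D)$. If $\eta$ is small
enough, it follows that $\|\Pi T_Eu\|_1\ge1/(4D)$, and so
$\|S_Eu\|_1\ge1/(16D)$.

Let $N$ be the ultraproduct of the $N_E$ along an ultrafilter
refining the inclusion order, and let $Sx$ be the limit of the
$S_Ex$. Take $K=\max\{16D,4\exp(J)\}$ and $\eta$ small. Then (ii)
holds, and (i) follows by interpolation between $L_1$ and $L_2$.
\end{proof}

Fix constants $K,c>0$ and put $\chi(t)=\min\{1,(t-c)_+/c\}$. By a
{\it form} on a tracial algebra $M$ we mean a map
$\Theta:M\times M\to L_1(N)$, where $N$ is some QWEP tracial algebra,
which is conjugate-linear in the first variable and linear in the
second, and satisfies
\[
[\Theta(x_i,x_j)]\ge0,\qquad\tau(\Theta(x,x))\le K^2\|x\|_2^2
\]
for all $x,x_1,\ldots,x_k\in M$. For the rest of this section a {\it
measure} is a finitely supported probability measure on the unitary
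group of $M$. We write
\[
\Theta_\mu(x,y)=\sum_u\mu(u)\Theta(ux,uy).
\]
The form is {\it admissible} if for all measures $\mu$ and $\nu$,
\begin{equation}\label{eq:adm}
(\tau\otimes\Tr)\,\chi\Bigl(\bigl[\nu(v)^{1/2}\nu(v')^{1/2}
\Theta_\mu(v,v')\bigr]_{v,v'}\Bigr)\ge c .
\end{equation}

\begin{lemma}\label{lem:exist}
If $M$ is as in Lemma~\ref{lem:model}, then some nonzero corner of
$M$ carries an admissible form, for suitable $K$ and $c$.
\end{lemma}

\begin{proof}
Take $K$ from Lemma~\ref{lem:model}. Choose $n\ge2$ with
\begin{equation}\label{eq:n}
\frac{n^3}{16K^{12}}-2n^2K^4\ge4,
\end{equation}
and apply that lemma with $\varepsilon=n^{-4}K^{-3}$. Replace $N$ by
$N\oplus N^{\rm op}$, with the average of the two traces, and replace
$S$ and $y$ by $S\oplus S$ and $y\oplus y$. For each unitary $u$,
\[
\re\tau(S(u)y(u)^*)\ge(K^{-1}-\varepsilon)^2-K\varepsilon
\ge\frac1{2K^2}.
\]
Since $M_0$ is of type II$_1$, we can write $M_0=M_n\otimes M_1$,
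where $M_1$ is isomorphic to a corner of $M$.

The $n^2$ Weyl unitaries $w$, products of powers of the cyclic shift
and of the diagonal matrix of $n$-th roots of unity, form an
orthogonal basis of $M_n$. For a unitary $x\in M_1$, let
$Y_x:M_n\to N$ be the linear map with $Y_x(w)=y(w\otimes x)$. Each
$e_{ij}$ is an absolutely convex combination of the $w$. Also
$\sum_{ij}b(e_{ij},e_{ij})=n^{-1}\sum_wb(w,w)$ for every sesquilinear
map $b$. Therefore
\begin{gather}
\|Y_x(e_{ij})\|\le K,\qquad
\|S(e_{ij}\otimes x)-Y_x(e_{ij})\|_1\le\varepsilon,\label{eq:y1}\\
\sum_{ij}|Y_x(e_{ij})|^2\le nK^2,\qquad
\sum_{ij}|Y_x(e_{ij})^*|^2\le nK^2,\label{eq:y2}\\
\re\sum_{ij}\tau\bigl(S(e_{ij}\otimes x)Y_x(e_{ij})^*\bigr)
\ge\frac n{2K^2}.\label{eq:y3}
\end{gather}

Let $\mu,\nu$ be measures on the unitary group of $M_1$. For indices
$g=(i,u)$ and $h=(j,v)$, put
\[
a_g=\mu(u)^{1/2}e_{i1}\otimes u,\quad
b_h=\nu(v)^{1/2}e_{1j}\otimes v,\quad
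z_{gh}=\mu(u)^{1/2}\nu(v)^{1/2}Y_{uv}(e_{ij}).
\]
Consider the matrices $\Gamma=[S(a_gb_h)]$ and $Z=[z_{gh}]$, with
norms taken for $\tau\otimes\Tr$. With independent standard complex
Gaussian variables $\gamma_g,\gamma'_h$, let
\[
x=\Bigl(\sum_g\gamma_ga_g\Bigr)\Bigl(\sum_h\gamma'_hb_h\Bigr),
\qquad z=\sum_{g,h}\gamma_g\gamma'_hz_{gh}.
\]
Then $\EE\|x\|_2^2=n$. Since $x$ factors through $e_{11}\otimes1$,
its support has trace at most $1/n$, so
$\|x\|_{4/3}\le n^{-1/4}\|x\|_2$. By (\ref{eq:y3}) and
Lemma~\ref{lem:model}(i),
\[
\frac n{2K^2}\le\re\EE\,\tau(S(x)z^*)
\le Kn^{1/4}\bigl(\EE\|z\|_4^4\bigr)^{1/4}.
\]
On the other hand, Wick's formula gives
\[
\EE\|z\|_4^4=\Bigl\|\sum z_{gh}^*z_{gh}\Bigr\|_2^2
+\Bigl\|\sum z_{gh}z_{gh}^*\Bigr\|_2^2+\|Z\|_4^4
+\sum\tau(z_{gh}^*z_{g'h}z_{g'h'}^*z_{gh'}).
\]
The first two terms are at most $n^2K^4$ by (\ref{eq:y2}). The last
is $\|Z\|_4^4$ computed in the opposite algebra, which equals
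$\|Z\|_4^4$ because we have symmetrized $N$. So (\ref{eq:n}) gives
$\|Z\|_4^4\ge2$.

Put $W=ZZ^*Z$ and $C=n^3K^3$. By (\ref{eq:y1}), the $(g,h)$-entry of
$W$ has norm at most $\mu(u)^{1/2}\nu(v)^{1/2}n^2K^3$, and hence
\[
\re(\tau\otimes\Tr)(\Gamma W^*)\ge\|Z\|_4^4-n^4K^3\varepsilon\ge1 .
\]
Each of $\|Z\|$, $\|Z\|_2$, $\|\Gamma\|_2$ is at most $nK$, so
$\|W\|,\|W\|_1\le C$. If $q$ is the spectral projection of $|\Gamma|$
for $(1/(2C),\infty)$, then
\[
1\le\|\Gamma(1-q)\|\,\|W\|_1+\|\Gamma q\|_1\|W\|
\le\tfrac12+C^2\bigl((\tau\otimes\Tr)(q)\bigr)^{1/2}.
\]
Thus $(\tau\otimes\Tr)(q)\ge1/(4C^4)$, whatever $\mu$ and $\nu$ are.

Now put $\tilde S(x)=[S(e_{ij}\otimes x)]\in L_2(M_n\otimes N)$ and
$\Theta(x,y)=\tilde S(x)^*\tilde S(y)$. This is a form on $M_1$, and
the matrix in (\ref{eq:adm}) is $\Gamma^*\Gamma$. So $\Theta$ is
admissible with $c=1/(4nC^4)$.
\end{proof}

The next proof uses a theorem of Goldstein \cite{Gol93}. If a bounded
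bilinear form $V$ on a \csa\ satisfies $V(a,b)=0$ for all
self-adjoint $a,b$ with $ab=0$, then $V(x,y)=\varphi(xy)+\psi(yx)$
for some bounded functionals $\varphi,\psi$.

\begin{lemma}\label{lem:rigid}
A tracial algebra $M$ which carries an admissible form has a nonzero
QWEP direct summand.
\end{lemma}

\begin{proof}
Since (\ref{eq:adm}) is required for all $\mu$ and $\nu$, three
operations preserve admissibility with the same $K$ and $c$:
\begin{itemize}
\item passing from $\Theta$ to $\Theta_\mu$;
\item passing to $(x,y)\mapsto\bigoplus_g\Theta(xg,yg)$, where the
summands are weighted by a measure;
\item taking limits in measure along an ultrafilter.
\end{itemize}

{\it Step 1: there is an admissible form with
$\Theta(u,u)=\Theta(1,1)$ for all unitaries $u$.} For positive
$a\in L_1(N)$ write $R(a)=(1+a)^{-1}$. The resolvent identity gives
\[
R(a)=R(h)-R(h)(a-h)R(h)+(R(h)-R(a))(1+a)(R(h)-R(a)).
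\]
So if $a$ is random, with finitely many values and mean $h$, then
\begin{equation}\label{eq:res}
\EE\|R(a)-R(h)\|_2^2\le\EE\,\tau(R(a))-\tau(R(h)).
\end{equation}
Let $\mu$ be uniform on a finite set $U$ of unitaries containing $1$,
let $\mu^i$ be its convolution powers, and let $r=|U|^3$. The numbers
\[
\beta_i=\sum_g\mu^{r-i}(g)\,\tau\bigl(R(\Theta_{\mu^i}(g,g))\bigr),
\qquad0\le i\le r,
\]
lie in $[0,1]$, so $\beta_i-\beta_{i+1}\le1/r$ for some $i$. Let
$\Theta^U(x,y)=\bigoplus_g\Theta_{\mu^i}(xg,yg)$, with weights
$\mu^{r-i-1}(g)$. For $a=\Theta^U(u,u)$, with $u$ distributed as
$\mu$, the right side of (\ref{eq:res}) is exactly
$\beta_i-\beta_{i+1}$. Hence
\[
\|R(\Theta^U(u,u))-R(\Theta^U(1,1))\|_2\le2/|U|\qquad(u\in U).
\]
A limit of the $\Theta^U$ as $U$ increases has the required property.

{\it Step 2: there is an admissible form with
$\Theta(x,y)=\Theta(1,x^*y)$ for all $x,y$.} Start from the form of
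Step 1. Let $e$ be a projection, and let $v,w$ be unitaries of $eMe$
and $(1-e)M(1-e)$. Since $\Theta(v+\zeta w,v+\zeta w)$ is constant
for $|\zeta|=1$, we have $\Theta(v,w)=0$. Therefore $\Theta(a,b)=0$
for self-adjoint $a,b$ with $ab=0$. For each $\omega\in N$,
Goldstein's theorem provides $\varphi,\psi\in M^*$ such that
\[
\tau(\omega\,\Theta_\mu(x,y))
=\varphi(x^*y)+\psi\Bigl(\sum_u\mu(u)\,uyx^*u^*\Bigr)
\]
for all $x,y,\mu$. By the Dixmier approximation theorem
\cite[Section 8.3]{KadRin86}, there is a net of measures along which
$\sum_u\mu(u)uzu^*$ converges in norm to the center-valued trace of
$z$, for every $z\in M$. As $yx^*$ and $x^*y$ have the same
center-valued trace, $\Theta_\mu(x,y)-\Theta_\mu(1,x^*y)$ tends to
$0$ weakly in $L_1(N)$. By Mazur's theorem, convex combinations of
these measures make the difference small in norm for any finite set
of pairs $(x,y)$. One more limit completes Step 2.

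{\it Step 3.} With the form of Step 2, the map $\Phi(x)=\Theta(1,x)$
from $M$ to $L_1(N)$ is completely positive, and
$\tau\circ\Phi\le K^2\tau$. Complete $M\otimes N$ for the inner
product $\tau(a^*\Phi(x^*y)b)$ of $x\otimes a$ and $y\otimes b$. This
gives a normal $M$--$N$ bimodule, which as a right module embeds in a
multiple of $L_2(N)$. Hence there are a normal $*$-homomorphism $\pi$
of $M$ into some $\tilde N=N\vt B(H')$, and a column
$\xi=\pi(1)\xi\in L_2(\tilde N)$, with $\Phi(x)=\xi^*\pi(x)\xi$.
Write ${\rm tr}=\tau\otimes\Tr$ and
$a_\nu=\sum_v\nu(v)\pi(v)a\pi(v)^*$, and put $\rho=\xi\xi^*$.

The matrix in (\ref{eq:adm}) is $A^*A$, where $A$ is the row with
entries $\nu(v)^{1/2}\pi(v)\xi$, and $AA^*=\rho_\nu$. Therefore
${\rm tr}\,(\rho_\nu-c)_+\ge c^2$ for every $\nu$. Choose a bounded
truncation $\rho'$ of $\rho$ with $\|\rho-\rho'\|_1\le c^2/2$. Since
$(t-c)_+\le t^2/(4c)$,
\[
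c^2\le{\rm tr}\,(\rho'_\nu-c)_++\frac{c^2}2
\le\frac{\|\rho'_\nu\|_2^2}{4c}+\frac{c^2}2 .
\]
So the closed convex set $\overline{\{\rho'_\nu\}}\subset L_2(\tilde N)$
does not contain $0$. Its unique element of least norm is positive
and commutes with $\pi(M)$. It has a nonzero spectral projection
$f\le\pi(1)$ of finite trace, and $x\mapsto\pi(x)f$ embeds a nonzero
direct summand of $M$ in the QWEP tracial algebra $f\tilde Nf$.
\end{proof}

\begin{theorem}\label{thm:1}
For a von Neumann algebra $M$, the following are equivalent.
\begin{description}
\item[(a)] $M$ is QWEP.
\item[(b)] $M_*$ is crudely finitely representable in $S_1$.
\item[(c)] $M$ is isomorphic, as a Banach space, to a quotient of
some $B(H)$.
\end{description}
\end{theorem}

\begin{proof}
That (a) implies (b) is part of Kirchberg's theorem. Assume (b). For
each finite-dimensional $E\subset M_*$, choose $T_E:E\to S_1$ with
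$\|x\|\le\|T_Ex\|_1\le D\|x\|$. The formula
$\langle Q((y_E)),x\rangle=\lim_E\Tr(y_ET_Ex)$, with the limit along
an ultrafilter refining the inclusion order, defines a bounded map
from an $\ell_\infty$-sum of copies of $B(\ell_2)$ to $M$. It is onto
by the Hahn--Banach theorem. Such a sum is complemented in some
$B(H)$, so (c) holds.

Property (c) passes to corners and to ranges of conditional
expectations. Suppose first that $M$ is semifinite and satisfies (c).
Every nonzero direct summand of $M$ has a nonzero corner which is
either of type I or a tracial algebra of type II$_1$. By
Lemmas~\ref{lem:exist} and~\ref{lem:rigid}, the summand has a nonzero
QWEP corner $fMf$. The part of $M$ under the central cover of $f$ is
a corner of some $fMf\vt B(H')$, and so is QWEP. By exhaustion, $M$
is an $\ell_\infty$-sum of QWEP algebras.

It remains to treat a properly infinite $M$. Then
$M\cong M\vt B(L_2({\bf R}))$. The crossed product $\tilde M$ of $M$
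by a modular group is the fixed point algebra of an action of
${\bf R}$ on this tensor product. Averaging with an invariant mean
shows that $\tilde M$ is the range of a conditional expectation. So
$\tilde M$ satisfies (c), and being semifinite, it is QWEP. Finally
$M$ is the fixed point algebra of the dual action, hence the range of
a conditional expectation on $\tilde M$.
\end{proof}

\begin{corollary}\label{cor:inv}
If there is a bounded linear surjection from a QWEP \csa\ $B$ onto a
\csa\ $A$, then $A$ is QWEP. In particular, QWEP is preserved by
Banach space isomorphisms and passes to complemented
$C^*$-subalgebras.
\end{corollary}

\begin{proof}
$A^{**}$ is a Banach space quotient of $B^{**}$, and so it satisfies
(c).
\end{proof}

\begin{remark}
By \cite{JNVWY} and \cite{Kir93}, the full \csa\ $C^*(\FF_2)$ of the
free group is not QWEP. It is therefore not a Banach space quotient
of the CAR algebra, of any other nuclear \csa, or of $C^*_r(\FF_2)$.
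\end{remark}

\section{Hilbertian operator spaces without a matrix
model}\label{sec:2}

We need two inequalities. If $g_i$ are the generators of
$\FF_\infty$ and $\lambda$ is the regular representation, then by
\cite{HaaPis93}, for all operators $a_i$,
\begin{equation}\label{eq:hp}
\Bigl\|\sum\lambda(g_i)\otimes a_i\Bigr\|
\le2\Bigl(\sum\|a_i\|^2\Bigr)^{1/2}.
\end{equation}
If the $a_i$ are free and have trace zero, Voiculescu's inequality
(see \cite{Jun05}) states that
\begin{equation}\label{eq:voi}
\Bigl\|\sum a_i\Bigr\|\le\max\|a_i\|
+2\Bigl(\sum\|a_i\|_2^2\Bigr)^{1/2}.
\end{equation}

\begin{theorem}\label{thm:2}
For each {\rm II}$_1$ factor $M$ with separable predual there are a
{\rm II}$_1$ factor ${\mathcal M}$ and a subspace $F$ of
${\mathcal M}_*$ such that
\begin{description}
\item[(a)] $F$ is $12$-isomorphic to a Hilbert space, and is the
range of a projection of norm at most $12$;
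\item[(b)] $F$ is completely isomorphic to a subspace of the predual
of a QWEP von Neumann algebra if and only if $M$ is QWEP.
\end{description}
\end{theorem}

\begin{proof}
Let $N$ be the free product of infinitely many copies of
$M\oplus M$. For $x\in M$, let $x^{(l)}$ be the element
$x\oplus(-x)$ of the $l$-th copy. Put
${\mathcal M}=L(\FF_\infty)\vt L(\FF_\infty)\vt N$, and index the
free generators as $g_{r,i}$.

Choose increasing finite-dimensional subspaces $E_r\subset M$ whose
union is dense in $L_1(M)$. Choose $n=n_r$ so that
$\|x\|\le n^{1/2}\|x\|_2$ on $E_r$, and let $\zeta$ be a primitive
$n$-th root of unity. For $x\in E_r$ and $1\le i,j\le n$, define
\[
X_{rij}(x)=\frac1n\sum_{l=1}^n\zeta^{l(i+j)}x^{(l)},\qquad
f_{rij}(x)=\lambda(g_{r,i})\otimes\lambda(g_{r,j})\otimes X_{rij}(x).
\]
Let $F$ be the closed span of all these elements in
$L_1({\mathcal M})$. By (\ref{eq:voi}),
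$\|X_{rij}(x)\|\le3\|X_{rij}(x)\|_2$. Two applications of
(\ref{eq:hp}) then give $\|f\|\le12\|f\|_2$ for every finite sum
$f=\sum f_{rij}(x_{rij})$. It follows that
$\|f\|_1\le\|f\|_2\le12\|f\|_1$. The orthogonal projection onto $F$
has norm at most $12$ on ${\mathcal M}$, and by duality on
$L_1({\mathcal M})$. This proves (a).

If $M$ is QWEP, so is ${\mathcal M}$, because embeddability in an
ultrapower of the hyperfinite factor is stable under free and tensor
products. For the converse, note that the matrix
$[f_{rij}(x)]_{i,j}$ is obtained from
${\rm diag}(x^{(1)},\ldots,x^{(n)})$ by multiplying on both sides by
unitaries of $M_n\otimes{\mathcal M}$. Hence
$(E_r,\|\cdot\|_1)$ embeds with distortion $1$ in the subspace
$S_1^n(F)$ of $S_1^n({\mathcal M}_*)=(M_n\otimes{\mathcal M})_*$.
Suppose that $u:F\to{\mathcal N}_*$ is a completely isomorphic
embedding, with ${\mathcal N}$ QWEP. Then ${\rm id}\otimes u$ embeds
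$S_1^n(F)$ in $(M_n\otimes{\mathcal N})_*$ with distortion at most
$\|u\|_{\rm cb}\|u^{-1}\|_{\rm cb}$. The latter space is finitely
representable in $S_1$. So $L_1(M)$ is crudely finitely representable
in $S_1$, and Theorem~\ref{thm:1} applies.
\end{proof}

\begin{remark}
Take for $M$ a factor which is not QWEP. Then $F$ embeds completely
isomorphically in the predual of no hyperfinite algebra, in
particular in none obtained from a representation of the
anticommutation relations.
\end{remark}

\section{Stability of Clarkson's inequality}\label{sec:3}

From now on $1\le p<\infty$ and $p\ne2$. Let $\vartheta$ be the sign
of $p-2$. For matrices $z_1,\ldots,z_n$ and independent random signs
$\epsilon_i$, put
\[
\Delta=\Delta(z_1,\ldots,z_n)=\vartheta\Bigl(\EE\Bigl\|
\sum\epsilon_iz_i\Bigr\|_p^p-\sum\|z_i\|_p^p\Bigr).
\]
The Clarkson--McCarthy inequality \cite{McC67} says that
$\Delta\ge0$. We need to know what happens when $\Delta$ is small.

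\begin{lemma}\label{lem:clark}
There is an integer $\kappa\ge1$, depending only on $p$, with the
following properties. Let $\xi_i=|z_i|^{p/2}$ and
$\psi=|z_1+\cdots+z_n|^{p/2}$.
\begin{description}
\item[(a)] There are positive matrices $P_i$ with sum $1$ such that
$\|P_i\psi-\xi_i\|_2^2\le2^{n+2}\kappa\Delta$ for all $i$.
\item[(b)] If $n=2$ and $\|z_i\|_p\le1$, then
$\Tr(\xi_1\xi_2)\le8(\kappa\Delta)^{1/2}+\Delta$.
\end{description}
\end{lemma}

\begin{proof}
Put $s=p/2$, $\sigma=p/4$, $a_i=|z_i|^2$, $h=\sum a_i$ and
$A_\epsilon=|\sum\epsilon_iz_i|^2$, so that $\EE A_\epsilon=h$. All
these matrices vanish on $\ker h$. We may therefore assume that $h$
is invertible, adding the projection onto $\ker h$ to $P_1$ at the
end. Write $\Delta=\Delta'+\Delta''$, where
\[
\Delta'=\vartheta(\EE\Tr A_\epsilon^s-\Tr h^s),\qquad
\Delta''=\vartheta\Bigl(\Tr h^s-\sum\Tr a_i^s\Bigr).
\]

Consider the functions
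\[
f(t)=\vartheta(t^s-1-s(t-1)),\qquad
g(t)=t^{s+1}f(1/t)=\vartheta(t-st^s+(s-1)t^{s+1}).
\]
They are positive on $(0,\infty)$ except for a double zero at $1$.
Moreover $f(0)>0$, $f$ is of order $t^{\max(s,1)}$ at infinity, and
$g$ is of order $t^{\min(s,1)}$ at $0$ and $t^{s+1}$ at infinity.
Hence for some $\kappa$ and all $t\ge0$,
\begin{equation}\label{eq:scalar}
(t^\sigma-1)^2\le\kappa f(t),\quad
(t^\sigma-t^{1/2})^2\le\kappa g(t),\quad
t^s(t^{1/2}-1)^2\le\kappa g(t).
\end{equation}
Let $h$ have orthonormal eigenvectors $v_k$ with eigenvalues
$\lambda_k$. For $a\ge0$, with orthonormal eigenvectors $u_j$ and
eigenvalues $\alpha_j$, put
\[
\langle\varphi\rangle_a=\sum_{j,k}\lambda_k^s\,|(u_j|v_k)|^2\,
\varphi(\alpha_j/\lambda_k).
\]
Then $\langle t^\gamma\rangle_a=\Tr(a^\gamma h^{s-\gamma})$ for
$\gamma\ge0$. So $\EE\langle f\rangle_{A_\epsilon}=\Delta'$, and the
first inequality in (\ref{eq:scalar}) gives
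$\EE\|A_\epsilon^\sigma-h^\sigma\|_2^2\le\kappa\Delta'$. In
particular,
\begin{equation}\label{eq:psi}
\|\psi-h^\sigma\|_2^2\le2^n\kappa\Delta' .
\end{equation}

Put $c_i=a_i^{1/2}h^{-1/2}$ and $P_i=c_i^*c_i$, so that
$\sum P_i=1$. We have
$\Tr(a_i^{s+1}h^{-1})=\Tr(a_i^sc_ic_i^*)\le\Tr a_i^s$, and
$\vartheta(s-1)>0$. Therefore
\[
\sum_i\langle g\rangle_{a_i}
\le\vartheta\sum_i\bigl(\Tr(a_ih^{s-1})-\Tr a_i^s\bigr)=\Delta'' .
\]
Computing matrix entries in the two eigenbases, we find
\[
\|c_ih^\sigma-\xi_i\|_2^2=\langle(t^\sigma-t^{1/2})^2\rangle_{a_i},
\qquad
\|\xi_ic_i-\xi_i\|_2^2=\langle t^s(t^{1/2}-1)^2\rangle_{a_i}.
\]
Both are at most $\kappa\Delta''$ by (\ref{eq:scalar}). Since
$P_ih^\sigma-\xi_i=c_i^*(c_ih^\sigma-\xi_i)+(\xi_ic_i-\xi_i)^*$,
\begin{equation}\label{eq:povm}
\|P_ih^\sigma-\xi_i\|_2\le2(\kappa\Delta'')^{1/2}.
\end{equation}
Now (a) follows from (\ref{eq:psi}) and (\ref{eq:povm}).

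In (b), (\ref{eq:povm}) gives
$\|h^\sigma-\xi_1-\xi_2\|_2\le4(\kappa\Delta)^{1/2}$, and
$\|\xi_1+\xi_2\|_2\le2$. Hence
\[
\|\xi_1+\xi_2\|_2^2\le\Tr h^s+16(\kappa\Delta)^{1/2}
\le\|\xi_1\|_2^2+\|\xi_2\|_2^2+\Delta+16(\kappa\Delta)^{1/2},
\]
which proves (b).
\end{proof}

A {\it system} $\Sigma$ consists of a finite set $V$, a partition of
$V$ into blocks, and a set ${\mathcal F}\subset V\times V$. A {\it
solution} in a tracial algebra is a family of projections $e_v$ which
sum to $1$ over each block and satisfy $e_ve_w=0$ for
$(v,w)\in{\mathcal F}$. We say that $\Sigma$ is {\it $m$-obstructed}
if
\begin{equation}\label{eq:obs}
\sum_{(v,w)\in{\mathcal F}}\Tr(P_v\psi P_w\psi)\ge\tfrac12\Tr\psi^2
\end{equation}
whenever $\psi$ and the $P_v$ are positive $m\times m$ matrices and
the $P_v$ sum to $1$ over each block. Put
$\delta_n=(2^{n+15}\kappa n^6)^{-1}$.

\begin{lemma}\label{lem:tensor}
Let $\Sigma$ be a system with $|V|\le n$, where $n\ge2$, which has a
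solution in $M$. For each $r$ there is a real subspace $X_r$ of
$L_p(M^{\otimes r})$, of dimension at most $n^r$, with the following
property. If $\Sigma$ is $m$-obstructed, every real-linear embedding
of $X_r$ in $\ell_p(S_p^m)$ has distortion at least
$(1+\delta_n)^{r/p}$. If $\Sigma$ is $m$-obstructed for all $m$, the
same holds for embeddings in $S_p$.
\end{lemma}

\begin{proof}
Let $W$ be the real vector space generated by $V$, subject to the
relations that all blocks have the same sum. Call a tuple
$(v_1,\ldots,v_j)$ a {\it test} if it lists a block or belongs to
${\mathcal F}$, each block being listed once. Define two finite
measures on $W$. The first is the sum, over all tests, of the laws of
$\sum\epsilon_iv_i$. The second is the sum, over all tests, of the
unit masses at $v_1,\ldots,v_j$. Call them $\alpha,\beta$ in this
order if $p<2$, and in the opposite order if $p>2$.

Assume that $\Sigma$ is $m$-obstructed. We claim that every linear
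$T:W\to S_p^m$ satisfies
\begin{equation}\label{eq:strict}
(1+\delta_n)\int\|Tx\|_p^p\,d\alpha(x)\le\int\|Tx\|_p^p\,d\beta(x).
\end{equation}
Put $z_v=Tv$, and normalize so that $\max\|z_v\|_p=1$. The difference
of the two integrals is the sum $\Delta_*$ of the defects $\Delta$ of
all tests, and the integral for the second measure is at most $3n^2$.
So it suffices to show that $\Delta_*\ge3n^2\delta_n$.

Put $\eta=(2^{n+2}\kappa\Delta_*)^{1/2}$ and suppose $\eta\le1/2$.
The matrix $\psi$ of Lemma~\ref{lem:clark} is the same for all
blocks. Part (a) of that lemma gives positive $P_v$, summing to $1$
over each block, with $\|P_v\psi-\xi_v\|_2\le\eta$. Since
$\max\|\xi_v\|_2=1$, we have $\|\psi\|_2\ge1/2$. For
$(v,w)\in{\mathcal F}$, part (b) gives
\[
\Tr(P_v\psi P_w\psi)\le\Tr(\xi_v\xi_w)+3\eta\le6\eta .
\]
By (\ref{eq:obs}), $1/8\le6n^2\eta$. Thus in every case
$\eta\ge1/(48n^2)$, which proves the claim.

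Summing over coordinates extends (\ref{eq:strict}) to maps into
$\ell_p(S_p^m)$. If it holds for all $m$, truncation extends it to
maps into $S_p$. For a linear map $T$ from $W^{\otimes r}$ into one
of these spaces, apply it in one variable at a time to obtain
\begin{equation}\label{eq:power}
(1+\delta_n)^r\int\|T(x_1\otimes\cdots\otimes x_r)\|^p\,d\alpha^r
\le\int\|T(x_1\otimes\cdots\otimes x_r)\|^p\,d\beta^r .
\end{equation}

The solution defines $j:W\to L_p(M)$ by $j(v)=e_v$. The projections
in each test are mutually orthogonal, so the integrals of
$\|jx\|_p^p$ for $\alpha$ and for $\beta$ have a common value $I>0$.
Let $X_r$ be the range of $j^{\otimes r}$, and suppose that
$\|x\|_p\le\|ux\|\le D\|x\|_p$ on $X_r$. Norms are multiplicative on
elementary tensors, so (\ref{eq:power}) for $T=uj^{\otimes r}$ gives
$(1+\delta_n)^rI^r\le D^pI^r$.
\end{proof}

\section{The size of matrix models}\label{sec:4}

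The main theorem of \cite{JNVWY} associates, in a computable way, a
synchronous game to each Turing machine $e$. If $e$ halts, the game
has a perfect synchronous strategy given by projections in a matrix
algebra. Otherwise every finite-dimensional strategy wins with
probability at most $1/2$.

Let $V$ be the set of question--answer pairs, with one block for each
question. Let ${\mathcal F}$ consist of the pairs which are rejected
and whose questions are asked with positive probability. A perfect
strategy as above is a solution of this system $\Sigma_e$. Given
$\psi$ and $P_v$ with $\Tr\psi^2=1$, the state
$\sum_i\psi e_i\otimes e_i$ and the measurements $P_v$ and $P_v^t$
form a strategy. Its probability of losing is at most the left side
of (\ref{eq:obs}). Thus:
\begin{itemize}
\item if $e$ halts, $\Sigma_e$ has a solution in a matrix algebra;
\item if $e$ does not halt, $\Sigma_e$ is $m$-obstructed for every
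$m$.
\end{itemize}

\begin{theorem}\label{thm:3}
There is a {\rm II}$_1$ factor $M$ with separable predual such that,
for each $p\ne2$, there is $c>0$ with the following property. For all
large $k$, some subspace of $L_p(M)$ of dimension at most $k$ has no
embedding in $S_p$ of distortion less than $k^c$. In particular,
$L_p(M)$ is isomorphic to no subspace of an ultrapower of $S_p$.
\end{theorem}

\begin{proof}
We first recall the standard argument showing that $\Sigma_e$ has a
solution for some non-halting $e$. A solution amounts to a tracial
state on the $*$-algebra defined by the relations of the system. The
values of such a state on words form a point of a compact product of
discs, subject to a computable list of closed semialgebraic
conditions. If there is no solution, finitely many of these
conditions are inconsistent, and Tarski's algorithm detects this. So
the systems without a solution form a recursively enumerable set. The
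non-halting machines do not, and the assertion follows.

Let $M_0$ be generated by such a solution. Let $M$ be a II$_1$ factor
with separable predual containing the infinite tensor power of $M_0$.
Apply Lemma~\ref{lem:tensor} with $r=\lfloor\log k/\log n\rfloor$,
and take the complex span of $X_r$.
\end{proof}

By compactness, for each $k$ and $D>1$ there is an $m$ such that all
$k$-dimensional subspaces of $S_p$ embed in $S_p^m$ with distortion
at most $D$. The next theorem shows that the least such $m$
eventually exceeds every computable function of $k$. It holds for
real and for complex scalars.

\begin{theorem}\label{thm:4}
Let $1\le p<\infty$, $p\ne2$. Let $f$ and $w$ be computable functions
on the positive integers, with positive integer values, and let $w$
be nondecreasing and unbounded. For all large $k$ there is a subspace
of $S_p$, of dimension at most $k$, every embedding of which in
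$\ell_p(S_p^{f(k)})$ has distortion at least $k^{1/w(k)}$.
\end{theorem}

\begin{proof}
Fix an integer $p_0\ge p$. Given a system $\Sigma$, put
$n=\max\{|V|,2\}$, and let $k(\Sigma)$ be the least $k\ge n$ with
$w(k)\ge4p_0n/\delta_n$. This is a computable function of $\Sigma$.
For $k\ge k(\Sigma)$ and $r=\lfloor\log k/\log n\rfloor$,
\begin{equation}\label{eq:rate}
n^r\le k,\qquad(1+\delta_n)^{r/p}\ge k^{1/w(k)} .
\end{equation}

By Kleene's recursion theorem there is a computable sequence of
machines $e(j)$ which behave as follows. Write
$k_j=k(\Sigma_{e(j)})+j$. The machine $e(j)$ computes $\Sigma_{e(j)}$
and $m_j=\max\{f(k):k\le k_{j+1}\}$. It then decides, by Tarski's
algorithm, whether $\Sigma_{e(j)}$ is $m_j$-obstructed. It halts if
so, and runs forever if not.

If $e(j)$ ran forever, $\Sigma_{e(j)}$ would be $m_j$-obstructed, and
$e(j)$ would halt. So $e(j)$ halts. Consequently $\Sigma_{e(j)}$ is
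$m_j$-obstructed and also has a solution in a matrix algebra.

Since $k_j\to\infty$, each $k\ge k_1$ satisfies $k_j\le k<k_{j+1}$
for some $j$, and then $f(k)\le m_j$. Lemma~\ref{lem:tensor} and
(\ref{eq:rate}) give the required real subspace $X_r$. In the complex
case take its complex span.
\end{proof}

There is a metric consequence, which extends the conclusion of
\cite{RegVid20} to arbitrary distortion.

\begin{corollary}
Let $p\ne2$, $D\ge1$, and let $f$ be computable. For some $n$ there
is a set of at most $n$ points in $S_p$ which has no bi-Lipschitz
embedding in $S_p^{f(n)}$ of distortion at most $D$.
\end{corollary}

\begin{proof}
We use Bourgain's discretization theorem in the form of
\cite{GilNaoSch12}. There is an absolute constant $C$ such that, if
$X$ has dimension $k$, $Y$ is infinite-dimensional, and an
$\exp(-(2k)^{Ck})$-net of the ball of $X$ embeds in $Y$ with
distortion $D$, then $X$ embeds in $Y$ with distortion at most $3D$.
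For $Y=\ell_p(S_p^m)$ the embedding may be taken linear, by
differentiation. The net can be chosen with at most $g(k)$ points,
where $g$ is computable and increasing. If the corollary failed,
every real subspace of $S_p$ of dimension at most $k$ would embed
linearly in $\ell_p(S_p^{f(g(k))})$ with distortion at most $3D$.
This contradicts Theorem~\ref{thm:4}, applied with any $w$ for which
$k^{1/w(k)}\to\infty$.
\end{proof}

The proof of Lemma~\ref{lem:model} uses the fact that a functional
whose norm is nearly attained at $1$ is nearly positive. This has no
obvious substitute for $p>1$.

\begin{problem}
Let $1<p<\infty$, $p\ne2$. If $L_p(M)$ is crudely finitely
representable in $S_p$, must $M$ be QWEP?
\end{problem}

The spaces of creation operators in \cite{NeaRus06} are homogeneous,
whereas our construction in section~\ref{sec:2} has no such symmetry.

\begin{problem}
Does every homogeneous Hilbertian subspace of the predual of a von
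Neumann algebra embed completely isomorphically in the predual of a
QWEP algebra?
\end{problem}

\begin{problem}
Can the distortion $k^{1/w(k)}$ in Theorem~\ref{thm:4} be replaced by
$k^c$ for some $c>0$?
\end{problem}

\end{document}
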